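\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{statement}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\PP{\mathbb P}
\def\Acal{\mathcal A}\def\Bcal{\mathcal B}\def\Rcal{\mathcal R}
\def\Ncal{\mathcal N}\def\Pcal{\mathcal P}\def\Ecal{\mathcal E}
\def\ii{\mathbf i}\def\h{\hbar}
\def\Xt{\widetilde X}\def\Jb{\overline J}\def\Ch{\widehat C}
\def\GL{\operatorname{GL}}\def\PGL{\operatorname{PGL}}\def\PU{\operatorname{PU}}
\def\Gr{\operatorname{Gr}}\def\diag{\operatorname{diag}}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
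\def\chr{\operatorname{char}}\def\KR{\operatorname{KR}}

\title{Cluster varieties and compactified Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 13F60. Secondary: 14H20, 14M15, 34M40, 57K18.}
\keywords{Cluster variety, positroid variety, braid variety, compactified Jacobian, Khovanov--Rozansky homology, Stokes phenomenon.}

\begin{document}

\begin{abstract}
We prove that the cluster variety of an irreducible plane curve singularity is homotopy equivalent to its compactified Jacobian. This is the topological part of a conjecture that goes back to Shende--Treumann--Zaslow and was stated for open positroid varieties by Galashin--Lam. Together with a theorem of Yuan, it yields the Oblomkov--Rasmussen--Shende conjecture in lowest $a$-degree for all algebraic knots, in the form that uses ordinary Poincar\'e polynomials.
\end{abstract}

\maketitle

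Open positroid varieties are cluster varieties \cite{GL1}, and this fact controls their cohomology \cite{LS}. For the top positroid variety modulo its torus, in the coprime case, the Betti numbers computed in \cite{GL2} are those of a very different space: the compactified Jacobian of a singularity $w^a=z^b$. More generally, every irreducible plane curve singularity $C$ has both a smooth affine cluster variety $X_C$ and a projective, usually singular, compactified Jacobian $\Jb_C$ of half the dimension. We prove the following; see Theorem~\ref{thm:main}.

\begin{statement}
For every irreducible plane curve singularity $C$, the spaces $X_C$ and $\Jb_C$ are homotopy equivalent.
\end{statement}

This was expected as part of a ``$P=W$'' conjecture that originates in \cite{STZ}; see \cite{GL2} for the positroid case and \cite{Tri} for a general formulation. The prediction comes from the singularities $w^a=z^b$. There $\Jb_C$ is the central fiber of a Hitchin system with a contracting $\C^*$-action, and one can appeal to wild nonabelian Hodge theory \cite{BB,BBAMY}. That route requires $C$ to be quasi-homogeneous, and we know of no earlier proof for a general singularity.

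The cohomology of $X_C$ is the part of lowest $a$-degree in the Khovanov--Rozansky homology of the knot of $C$ \cite{GL2,Tri}. Oblomkov, Rasmussen and Shende \cite{ORS} conjectured that this knot homology is computed by the Hilbert schemes of points on $C$. At the level of Euler characteristics, their conjecture is a theorem of Maulik \cite{Mau}. In lowest $a$-degree, it has been verified for torus knots \cite{ORS,Mel1} and for certain cables of them \cite{GMO,CGHM}, by computing the two sides separately. Our theorem compares the two sides without computing either. It matches the homological gradings and the Lefschetz operators (Corollary~\ref{cor:hodge}). With Yuan's theorem \cite{Yua} on the perverse filtration of $\Jb_C$, it matches both gradings for all algebraic knots (Corollary~\ref{cor:ORS}).

Two things are not proved here. We show that the weight and perverse filtrations have the same graded dimensions, but not that they are equal. Also, \cite{ORS} use virtual Poincar\'e polynomials of Hilbert schemes, while we obtain the ordinary ones. The two agree when the cohomology is pure, as is expected (cf.\ \cite{GKM}).

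The proof is local and elementary. Up to homotopy, $\Jb_C$ parametrizes holomorphic matrices $A(z)$ with spectral curve $C$. For small $\h$, the growth of the solutions of $\h\Psi'=A\Psi$ along rays defines a point of $X_C$. Conversely, a point of $X_C$ prescribes $\Psi^*\Psi$ on a circle, and a loop group factorization recovers $A$. The first step uses classical WKB analysis \cite{Was}, in the spirit of \cite{KNPS}. The second is suggested by Donaldson's boundary value problem \cite{Don}.

\subsection*{Outline}
We define $X_C$ in Section~\ref{sec:X} and describe $\Jb_C$ by matrices in Section~\ref{sec:J}. Section~\ref{sec:main} states the comparison between matrices and flags (Theorem~\ref{thm:RH}), which holds for all reduced singularities, and derives its consequences. The comparison is proved in Section~\ref{sec:proof}.

\medskip
Throughout, $n\geq2$, and $f\in\C\{z\}[w]$ is reduced and monic of degree $n$ with $f(0,w)=w^n$. We let $C$ be the germ $\{f=0\}$, and write $K:=\operatorname U(n)$, $\ii:=\sqrt{-1}$ and $D_r:=\{|z|\leq r\}$.

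\section{The cluster variety of a singularity}\label{sec:X}

\subsection{Sectors}
The roots $y_1,\dots,y_n$ of $f$ are Puiseux series in $z$. Set
\[q_i:=\int_0^z y_i\,dz,\qquad u_i:=\Re q_i,\qquad Q:=\diag(q_1,\dots,q_n).\]
For $i\neq j$, there are $c_{ij}\neq0$ and a rational number $k_{ij}>1$ such that, as $z\to0$,
\begin{equation}\label{eq:lead}
z(y_i-y_j)=c_{ij}z^{k_{ij}}(1+o(1)),\qquad q_i-q_j=k_{ij}^{-1}c_{ij}z^{k_{ij}}(1+o(1)).
\end{equation}
An angle $\theta$ is a \emph{Stokes direction} if $\Re(c_{ij}e^{\ii k_{ij}\theta})=0$ for some $i\neq j$. There are finitely many modulo $2\pi$. By compactness of the circle, we can choose non-Stokes directions $\varphi_1<\dots<\varphi_\ell<\varphi_{\ell+1}=\varphi_1+2\pi$ and angles $\alpha_a\in(0,\pi)$ such that
\begin{equation}\label{eq:alpha}
\Re\bigl(e^{\ii\alpha_a}c_{ij}e^{\ii k_{ij}\theta}\bigr)\neq0\qquad\text{for all $i\neq j$ and $\theta\in[\varphi_a,\varphi_{a+1}]$.}
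\end{equation}
In particular, $\Re(c_{ij}e^{\ii k_{ij}\theta})$ changes sign at most once on each of these intervals.

Let $\Sigma_a$ be the closed sector between the rays $\varphi_a$ and $\varphi_{a+1}$, and let $W_a$ be a thin closed wedge centered on the ray $\varphi_a$. Fix $r_0>0$ such that the coefficients of $f$ are holomorphic near $D_{r_0}$ and, for $0<|z|\leq r_0$ and $i\neq j$:
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} $\Re(e^{\ii\alpha_a}z(y_i-y_j))\neq0$ on $\Sigma_a$;
\item\label{S2} $\Re(z(y_i-y_j))\neq0$ and $u_i\neq u_j$ on $W_a$;
\item\label{S3} if $u_i<u_j$ on both boundary rays of $\Sigma_a$, then $u_i<u_j$ on $\Sigma_a$.
\end{enumerate}
All radii below are at most $r_0$.

\subsection{Flags}
A \emph{frame} on $\Sigma_a$ is a matrix $E\in\GL_n(\C)$ whose columns $e_i$ are indexed by the roots of $f$ on $\Sigma_a$. On each boundary ray of $\Sigma_a$ it determines a complete flag, whose $k$-th subspace is spanned by the $e_i$ with the $k$ smallest values of $u_i$. A system of frames $(E_a)_{a\in\Z/\ell}$ is \emph{compatible} if $E_{a-1}$ and $E_a$ determine the same flag $F_a$ on the ray $\varphi_a$, for all $a$. Let $\Xt$ be the variety of tuples $x=(F_a)$ that arise in this way.

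Equivalently, $F_a$ and $F_{a+1}$ are required to be in relative position $w_a$, where $w_a\in S_n$ records how the order of the $u_i$ changes across $\Sigma_a$. Let $\beta$ be the product of the positive braid lifts of $w_1,\dots,w_\ell$. Then $\Xt=\Xt(\beta)$ is the variety of closed chains of flags of type $\beta$. Up to $\GL_n$-equivariant isomorphism, $\Xt(\beta)$ is unchanged by braid moves and by cyclic shifts of the word $\beta$.

Let $\beta_C$ be the braid traced by the $y_i$ as $z$ goes around a small circle. Its closure is the link of $C$. Let $\Delta$ be the half twist.

\begin{lemma}\label{lem:braid}
We have $\Xt\cong\Xt(\Delta^2\beta')$ for a positive braid $\beta'$ conjugate to $\beta_C$.
\end{lemma}
\begin{proof}
Consider the braid traced by the points $q_i(re^{\ii\theta})$ for small $r$. Each $\arg(q_i-q_j)$ increases with $\theta$, so all crossings in the projection to the real axis are positive. By \eqref{eq:alpha}, two strands cross at most once over each sector. Hence this braid is $\beta$. The same reasoning shows that $\beta_C$ is conjugate to a positive braid.

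By \eqref{eq:lead}, the points $(1-t)q_i+tzy_i$ are distinct for $t\in[0,1]$. Multiplication by $z$ adds a full twist, so $\beta$ is conjugate to $\Delta^2\beta_C$. By \cite{EM}, repeated cycling of a braid reaches the largest power of $\Delta$ that divides any of its conjugates. Cycling a positive braid is a composition of braid moves and cyclic shifts.
\end{proof}

Fixing the two opposite flags joined by the first $\Delta$ gives $\Xt\cong\PGL_n\times^TX(\Delta\beta')$. Here $T$ is the diagonal torus of $\PGL_n$, and $X(\Delta\beta')$ is the braid variety, which is smooth, affine and nonempty \cite{CGGS}. In particular, $\Xt$ is smooth and nonempty.

Suppose that $C$ is irreducible, with delta invariant $\delta$. Then $\beta'$ closes up to a knot and $T$ acts freely \cite{CGGS}. The quotient
\[X_C:=\Xt/\PGL_n=X(\Delta\beta')/T\]
is a smooth affine variety of dimension $2\delta$. It is the cluster variety, without frozen variables, of the quiver of $\beta'$; see \cite{SW,CGGLSS,GLSBS}.

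\begin{example}\label{ex:positroid}
Let $f=w^n-z^{N-n}$ with $N>n$ coprime to $n$. Then $\Xt$ parametrizes $N$-tuples of points of $\PP^{n-1}$ in which any $n$ cyclically consecutive points are independent \cite{STWZ}. Thus $X_C$ is the quotient of the top open positroid variety $\Pi^\circ_{n,N}\subset\Gr(n,N)$ by the torus that rescales the columns. For $(n,N)=(2,5)$ it is the cluster variety of type $A_2$, while $\Jb_C$ is a cuspidal cubic. Both are homotopy equivalent to $S^2$.
\end{example}

\section{Compactified Jacobians and matrices}\label{sec:J}

Let $\Rcal_r$ be the Banach algebra of continuous functions on $D_r$ that are holomorphic in the interior. Let $\Bcal_r:=\operatorname{Mat}_n(\Rcal_r)$, write $\chr A:=\det(w-A(z))$, and set
\[\Acal_r:=\{A\in\Bcal_r\mid\chr A=f\}.\]
The group $K$ acts on these spaces by conjugation.

\subsection{Correcting the spectral curve}

\begin{lemma}\label{lem:retract}
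There is a continuous $K$-equivariant retraction $\kappa$ of an open neighborhood of $\Acal_r$ in $\Bcal_r$ onto $\Acal_r$.
\end{lemma}
\begin{proof}
The discriminant of $f$ is $z^d$ times a unit, so $af+b\,\partial_wf=z^d$ for some $a,b\in\Rcal_r[w]$. The polynomial matrices of degree less than $2d$ whose characteristic polynomial is congruent to $f$ modulo $z^{2d}$ form a $K$-stable algebraic set. It is an equivariant neighborhood retract: use the gradient flow of the sum of the squared absolute values of its equations \cite{Loj}. Apply this retraction to the Taylor polynomial of $A$, leaving the higher terms unchanged. This gives a matrix $A_1$ with $\chr A_1\equiv f$ modulo $z^{2d}$.

We now work in the closed commutative algebra generated by $\Rcal_r$ and $A_1$. By the Cayley--Hamilton theorem, $f(A_1)=z^{2d}e$ for an element $e$ of this algebra, which depends continuously on $A$ and vanishes for $A\in\Acal_r$. For small $e$, the element $b_1:=b(A_1)(1-z^da(A_1)e)^{-1}$ satisfies $b_1\,\partial_wf(A_1)=z^d$. Taylor's formula gives
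\[f(A_1+z^db_1Y)=z^{2d}\bigl(e+Y+Y^2p(Y)\bigr)\]
for a polynomial $p$ whose coefficients are continuous in $A$. For $A$ near $\Acal_r$, the contraction principle gives a unique small $Y$ that makes this vanish. It is continuous and equivariant, and it is zero on $\Acal_r$.

Set $\kappa(A):=A_1+z^db_1Y$. After shrinking the neighborhood, $\kappa(A)$ has distinct eigenvalues on the circle $|z|=r$. They are roots of $f$, so $\chr\kappa(A)=f$.
\end{proof}

\subsection{The compactified Jacobian}
Suppose that $C$ is irreducible, and parametrize it by $z=\tau^n$, $w=y(\tau)$. Its local ring $\mathcal O_C$ has codimension $\delta$ in $\C\{\tau\}$. Let $\Jb_C$ be the projective variety of $\mathcal O_C$-submodules $M\subset\C\{\tau\}$ of codimension $\delta$. All of them contain a fixed power of the maximal ideal of $\C\{\tau\}$. If $\Ch$ is a rational projective curve whose only singularity is $C$, then $\Jb_C$ is homeomorphic to the compactified Jacobian of $\Ch$ \cite{Bea}.

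A constant matrix that commutes with $A\in\Acal_r$ acts on each eigenline by a locally constant scalar. Since $C\setminus\{0\}$ is connected, the matrix is scalar. Thus $\PU(n)$ acts freely on $\Acal_r$.

\begin{proposition}\label{prop:J}
If $C$ is irreducible, then $\Acal_r/K$ is weakly homotopy equivalent to $\Jb_C$, compatibly with restriction to smaller disks.
\end{proposition}
\begin{proof}
Let $\Rcal'$ be the analog of $\Rcal_r$ for the disk $|\tau|^n\leq r$. It is a free $\Rcal_r$-module with basis $1,\tau,\dots,\tau^{n-1}$. For a row vector $\xi\in(\Rcal')^n$, let $[\xi]\in\Bcal_r$ be its matrix in this basis. Set
\[\Pcal:=\{(A,\xi)\in\Acal_r\times(\Rcal')^n\mid \xi A=y\xi,\ \det[\xi]\in z^\delta\Rcal_r^\times\}.\]

The entries of $\xi$ span a module $M\in\Jb_C$ over $\C\{z\}$. Each $M$ arises from a polynomial $\xi$, by Hermite normal form. Projecting such a $\xi$ to nearby modules gives local sections of $\Pcal\to\Jb_C$, since the new determinant is divisible by $z^\delta$ and close to the old one. Hence $\Pcal\to\Jb_C$ is a principal $\GL_n(\Rcal_r)$-bundle.

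We claim that $\Pcal\to\Acal_r$ is a principal bundle for $\Gamma:=(\Rcal')^\times$. Two vectors $\xi$ over the same $A$ are proportional and do not vanish for $\tau\neq0$. Comparing determinants at $0$, their ratio lies in $\Gamma$. It remains to construct local sections.

Fix $A_0\in\Acal_r$. For $|z|=r$, the covectors that annihilate no eigenline of $A_0(z)$ form a copy of the connected space $(\C^*)^n$. So we may choose such covectors $v(z)$ continuously on the circle. Approximating by a Laurent polynomial and multiplying by a power of $z$, we may take $v$ polynomial. For $A$ near $A_0$, the vector
\[\eta(\tau):=v(\tau^n)\operatorname{adj}\bigl(y(\tau)-A(\tau^n)\bigr)\]
satisfies $\eta A=y\eta$ and has no zeros on the boundary circle. The number $m$ of zeros of $\det[\eta]$ is locally constant in $A$. Its order at $z\neq0$ is the sum of the orders of $\eta$ at the $n$-th roots of $z$.

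Let $P(\tau)$ be the monic polynomial of degree $m$ whose nonzero roots are the nonzero zeros of $\eta$, with multiplicities. Near a point $\tau\neq0$, the vector $\eta$ is a scalar function times a nonvanishing eigenvector, both continuous in $A$. So $P$ is continuous in $A$ by Hurwitz's theorem. Put $\xi:=\tau^\delta\eta/P$. Then $\det[\xi]\in z^\delta\Rcal_r^\times$, and $\xi$ is holomorphic away from $0$.

Let $b$ be the smallest order at $0$ of an entry of $\xi$. The module $M$ spanned by $\xi$ contains a copy of $\mathcal O_C$ generated in order $b$, so it has codimension at most $\delta$ in $\tau^b\C\{\tau\}$. On the other hand, $\det[\xi]$ shows that this codimension is $\delta-b$. Thus $b\geq0$ and $\xi\in(\Rcal')^n$. By the maximum principle, $\xi$ is continuous in $A$. This proves the claim.

Now divide $\Pcal$ by $\C^*K\subset\GL_n(\Rcal_r)$. The quotient is a fiber bundle over $\Jb_C$ with fiber $\GL_n(\Rcal_r)/\C^*K$, and a fiber bundle over $\Acal_r/K$ with fiber $\Gamma/\C^*$. Both fibers are contractible, by the homotopy $g(z)\mapsto g(tz)$ and the polar decomposition. The construction commutes with restriction.
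\end{proof}

\section{Clusters, Jacobians and knot homology}\label{sec:main}

\subsection{Main result}
Write $[S,Y]_K$ for the set of $K$-equivariant homotopy classes of maps $S\to Y$.

\begin{theorem}\label{thm:RH}
Let $f$ be reduced. For compact metrizable $K$-spaces $S$, there is a bijection
\[\Phi_*:\varinjlim_{r\to0}\,[S,\Acal_r]_K\longrightarrow[S,\Xt]_K\]
that is natural in $S$.
\end{theorem}

We prove this in Section~\ref{sec:proof}.

\begin{theorem}\label{thm:main}
If $C$ is irreducible, then $X_C$ is homotopy equivalent to $\Jb_C$.
\end{theorem}
\begin{proof}
The group $\PU(n)$ acts freely on $\Acal_r$ and on $\Xt$. A map from a finite complex $B$ to either quotient is the same as a principal $\PU(n)$-bundle $S\to B$ with an equivariant map from $S$, and homotopic maps have isomorphic bundles. So Theorem~\ref{thm:RH} gives a natural bijection $\varinjlim[B,\Acal_r/K]\to[B,\Xt/K]$.

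The source is $[B,\Jb_C]$ by Proposition~\ref{prop:J}. The target is $[B,X_C]$, since $\Xt/K\to X_C$ is a bundle with contractible fiber $\PGL_n/\PU(n)$. Both $\Jb_C$ and $X_C$ have the homotopy type of finite complexes, so Yoneda's lemma applies.
\end{proof}

For instance, the Jacobian of $w^n=z^{N-n}$ is paved by affine spaces \cite{Pio}. By Example~\ref{ex:positroid}, the torus quotient of $\Pi^\circ_{n,N}$ therefore has torsion-free integral cohomology.

\subsection{Background on the two cohomology rings}
Assume that $C$ is irreducible and singular. The cohomology of $X_C$ is of Hodge--Tate type, so that $H^j(X_C,\C)=\bigoplus_pH^{j,(p,p)}$. The \emph{curious Lefschetz theorem} \cite{LS,Mel2,GLSBS} provides a class $\omega\in H^{2,(2,2)}$ such that
\begin{equation}\label{eq:CL}
\omega^{\delta-p}:H^{j,(p,p)}\longrightarrow H^{j+2\delta-2p,(2\delta-p,2\delta-p)}\quad\text{is an isomorphism for $p\leq\delta$.}
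\end{equation}

Let $\KR_C(q,t)$ be the coefficient of the lowest power of $a$ in the Poincar\'e polynomial of the reduced Khovanov--Rozansky homology of the knot of $C$. We use the conventions of \cite{ORS} and normalize the constant term to be $1$, so the trefoil gives $1+q^4t^2$. The description of this homology by braid varieties (\cite{Tri}; see also \cite{GL2,CGGS}) reads
\begin{equation}\label{eq:KR}
\KR_C(q,t)=\sum_{j,p}\dim H^{j,(p,p)}\,q^{2p}t^j.
\end{equation}

The cohomology of $\Jb_C$ carries the perverse filtration $P_0\subset\dots\subset P_{2\delta}$, with $\Gr^P_kH^j=0$ for $k>j$. Let $P_t(Y):=\sum_j\dim H^j(Y,\Q)\,t^j$, and let $C^{[m]}_0$ be the punctual Hilbert scheme of length $m$ subschemes of $C$. Then
\begin{equation}\label{eq:Mac}
(1-q)\sum_{m\geq0}P_t(C_0^{[m]})\,q^m=\sum_{j,k}\dim\Gr^P_kH^j(\Jb_C)\,q^kt^j.
\end{equation}
This is the local form of the Macdonald formula of \cite{MY,MS}. The latter states that the right side equals $(1-q)(1-qt^2)\sum_mP_t(\Ch^{[m]})q^m$, and \eqref{eq:Mac} follows in two steps.

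First, let $\infty\in\Ch$ be a smooth point. The Gysin map $H_j(\Ch^{[m]})\to H_{j-2}(\Ch^{[m-1]})$ of the divisor of subschemes containing $\infty$ is surjective \cite{Ren}. So removing $\infty$ multiplies the generating series by $1-qt^2$. Second, $(\Ch\setminus\infty)^{[m]}$ maps properly to $\operatorname{Sym}^m\C$, where $0\in\C$ is the singular point. This map is topologically trivial over each stratum on which $0$ has fixed multiplicity. These strata are stable under scaling, so the total space has the cohomology of the central fiber $C_0^{[m]}$.

\subsection{Consequences}
Let $\Theta\in H^2(\Jb_C)$ be an ample class. The Jacobson--Morozov filtration of the nilpotent operator $\Theta\cup$, indexed as a decreasing filtration $L^\bullet$ centered at $\delta$, is called the \emph{Lefschetz filtration}.

\begin{corollary}\label{cor:hodge}
The ring isomorphism $H^*(X_C,\C)\cong H^*(\Jb_C,\C)$ takes the Hodge filtration to the Lefschetz filtration. Hence
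\[\KR_C(q,t)=\sum_{j,p}\dim\Gr_L^pH^j(\Jb_C)\,q^{2p}t^j,\qquad\text{and in particular}\quad\KR_C(1,t)=P_t(\Jb_C).\]
\end{corollary}
\begin{proof}
The spaces $C_0^{[0]}$ and $C_0^{[1]}$ are points, and $C_0^{[2]}$ is $\PP^1$. By \eqref{eq:Mac}, $H^2(\Jb_C)$ is one-dimensional. So $\omega$ corresponds to a nonzero multiple of $\Theta$. By \eqref{eq:CL}, the Jacobson--Morozov filtration of $\omega$ is $\bigoplus_{p'\geq p}H^{*,(p',p')}$, which is the Hodge filtration. Now apply \eqref{eq:KR}.
\end{proof}

Maulik and Yun \cite{MY} conjectured that, for an integral curve with planar singularities, the perverse and Lefschetz filtrations are opposite: $H^*(\Jb_C)=P_k\oplus L^{k+1}$ for all $k$. This is the main theorem of the preprint \cite{Yua}, which we use only in the next statement. It gives $\dim\Gr_k^PH^j=\dim\Gr^k_LH^j$. Combining this with Corollary~\ref{cor:hodge} and \eqref{eq:Mac}, we obtain the following.

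\begin{corollary}\label{cor:ORS}
For every irreducible plane curve singularity $C$, we have
\[\dim\Gr^W_{2k}H^j(X_C)=\dim\Gr^P_kH^j(\Jb_C)\qquad\text{for all $j,k$,}\]
and
\[\KR_C(q,t)=(1-q^2)\sum_{m\geq0}P_t(C_0^{[m]})\,q^{2m}.\]
\end{corollary}

\section{From matrices to flags and back}\label{sec:proof}

Here $f$ is any reduced polynomial as above. In Sections~\ref{sec:tame}--\ref{sec:inverse}, $\h$ denotes a sequence of positive numbers tending to $0$. Other objects vary along the sequence unless they are said to be fixed. For positive definite Hermitian matrices depending on $z$, we write $H\sim H'$ if
\[e^{-o(1/\h)}H'\leq H\leq e^{o(1/\h)}H'\]
uniformly on the set under consideration.

\subsection{Tame sequences}\label{sec:tame}
Let $Y\subset\R^m$ be a fixed locally closed semialgebraic set. A sequence $y\in Y$ is \emph{tame} if $|y|$ and $1/\operatorname{dist}(y,\overline Y\setminus Y)$ are at most $e^{o(1/\h)}$. For $Y=\GL_n(\C)$, this says that $\|y^{\pm1}\|\leq e^{o(1/\h)}$. Two sequences are \emph{close with rate} $c>0$ if their distance is eventually at most $e^{-c/\h}$. A sequence in $Y$ that is close to a tame one is tame.

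The {\L}ojasiewicz inequalities \cite[Section~2.6]{BCR} have the following consequences for a fixed continuous semialgebraic map $g$ between such sets.
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} The map $g$ takes tame sequences to tame sequences, and close tame sequences to close sequences.
\item\label{T2} If $g:Y\to\R^k$ has a zero, $y$ is tame, and $g(y)$ is close to $0$, then $y$ is close to a sequence of zeros of $g$.
\end{enumerate}
In both cases, the rate is multiplied by a positive constant that depends only on $g$.

Embed $\Xt$ in a Euclidean space by recording the orthogonal projections onto the subspaces of each flag. Since $\Xt$ is smooth, the nearest point projection $\pi:\Ncal\to\Xt$ is defined and continuous on a $K$-stable open semialgebraic neighborhood $\Ncal$. By \ref{T1}, a sequence close to a tame $x\in\Xt$ eventually lies in $\Ncal$, and its projection is close to $x$.

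\subsection{Model metrics}
For a frame $E$ on $\Sigma_a$, let
\[H_E(z):=(e^{Q(z)/\h}E^{-1})^*(e^{Q(z)/\h}E^{-1}).\]
In this Hermitian form, the vector $\sum c_ie_i$ has squared norm $\sum|c_i|^2e^{2u_i(z)/\h}$. We use the same formula on $W_a$ and $W_{a+1}$.

A point $x=(F_a)\in\Xt$ has canonical frames. If $u_i$ is the $k$-th smallest value on the ray $\varphi_a$ and the $l$-th smallest on the ray $\varphi_{a+1}$, let $e_i$ be a unit vector in $F_a^k\cap F_{a+1}^l$ orthogonal to
\[F_a^{k-1}\cap F_{a+1}^l+F_a^k\cap F_{a+1}^{l-1}.\]
These frames are compatible and have flags $x$. Up to the phases of their columns, they are continuous, semialgebraic and $K$-equivariant in $x$. We write $H_x$ for the resulting forms $H_E$, which do not depend on the phases.

\begin{lemma}\label{lem:model}\
\begin{enumerate}[label=\textup{(\roman*)}]
\item\label{m1} Let $(E_a)$ be a tame compatible system with flags $x$. Then $x$ is tame, $H_{E_{a-1}}\sim H_{E_a}$ on $W_a$, and $H_{E_a}\sim H_x$ on $\Sigma_a$.
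\item\label{m2} If $E$ is tame and $E'$ is close to $E$ with rate $c$, then $H_E\sim H_{E'}$ wherever $4\max_i|u_i|\leq c$.
\item\label{m3} Let $E$ be a tame frame on $\Sigma_a$, and let $z$ lie on a boundary ray, with $|z|\geq\rho_0$ for a fixed $\rho_0>0$. If $H\sim H_E(z)$, then $H$ eventually has distinct eigenvalues. Its flag of eigenvectors, ordered by increasing eigenvalue, is close to the flag of $E$, with a rate that depends only on $f$ and $\rho_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For two frames $E,E'$ with $T=E^{-1}E'$, we have $H_E\sim H_{E'}$ if and only if the matrices $e^{Q/\h}T^{\pm1}e^{-Q/\h}$ have norm at most $e^{o(1/\h)}$. Conjugation by $e^{Q/\h}$ multiplies the absolute value of the $(i,j)$ entry by $e^{(u_i-u_j)/\h}$.

In \ref{m1}, tameness of $x$ and of its canonical frames follows from \ref{T1}. In each of the two comparisons, \ref{S2} and \ref{S3} show that $(T^{\pm1})_{ij}\neq0$ forces $u_i\leq u_j$ on the region in question. In \ref{m2}, we have $\|T^{\pm1}-1\|\leq e^{(o(1)-c)/\h}$. This proves both parts.

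For \ref{m3}, number the roots so that $u_1(z)<\dots<u_n(z)$. By the minimax principle, the eigenvalues of $H$ are $e^{(2u_k+o(1))/\h}$. A unit vector $v$ in the span of $e_1,\dots,e_k$ satisfies $v^*Hv\leq e^{(2u_k+o(1))/\h}$. Its component along the top $n-k$ eigenvectors is therefore at most $e^{(u_k-u_{k+1}+o(1))/\h}$.
\end{proof}

\subsection{From matrices to flags}
For $A\in\Bcal_r$, let $\Psi_A$ be the solution of $\h\Psi'=A\Psi$ with $\Psi_A(0)=1$. For $0<\rho<r$, take the flags of eigenvectors of $\Psi_A^*\Psi_A$ at the $\ell$ points $\rho e^{\ii\varphi_a}$, and apply $\pi$ to this tuple. Denote the result by $\Phi_{\h,\rho}(A)\in\Xt$. It is defined on an open set of triples $(\h,\rho,A)$, where it is continuous and $K$-equivariant.

\begin{proposition}\label{prop:WKB}
There is a constant $\lambda\in(0,1)$ with the following property. Fix $r$ and $\rho_0>0$. Suppose that $A\in\Bcal_r$ converges to $A_\infty\in\Acal_r$ and that $\rho\in[\rho_0,\lambda r]$. Then $x:=\Phi_{\h,\rho}(A)$ is eventually defined, it is tame, and
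\[\Psi_A^*\Psi_A\sim H_x\quad\text{on $D_{r_1}$,}\]
where $r_1\in(0,\rho_0)$ depends only on $f$ and $\rho_0$.
\end{proposition}
\begin{proof}
We first find tame frames $E_a$ such that
\begin{equation}\label{eq:sector}
\Psi_A^*\Psi_A\sim H_{E_a}\quad\text{on $\Sigma_a\cap D_{\lambda r}$.}
\end{equation}
Use the coordinate $s=\log z$. Consider closed parallelograms $\Pi$ with two horizontal sides on the lines $\Im s=\varphi_a$ and $\Im s=\varphi_{a+1}$, and two sides parallel to $e^{\ii\alpha_a}$. Choose $\lambda$, depending only on these angles, so that for every small $\sigma>0$ there is such a $\Pi$ inside $\{|z|<r\}$ that contains $\Sigma_a\cap\{\sigma\leq|z|\leq\lambda r\}$. Fix $\sigma$ and $\Pi$.

Let $i\neq j$ and $\vartheta:=z(y_i-y_j)$. By \ref{S1} and \ref{S2}, there are a corner $s_*$ of $\Pi$ and $c>0$ such that every $s\in\Pi$ can be reached from $s_*$ by a path on which $\Re(\vartheta\,ds)\leq-c|ds|$. The path runs along a horizontal side and then parallel to $e^{\ii\alpha_a}$. For $g$ holomorphic on $\Pi$, the formula
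\[Y(s)=\frac1\h\int_{s_*}^s\exp\Bigl(\frac1\h\int_{s'}^s\vartheta\Bigr)g(s')\,ds'\]
therefore solves $\h\,dY/ds-\vartheta Y=g$ with $\sup|Y|\leq c^{-1}\sup|g|$.

Choose a fixed holomorphic invertible matrix $P$ near $\Pi$ with $P^{-1}A_\infty P=\diag(y_i)$. The substitution $\Psi=P\chi$ gives $\h\,d\chi/ds=(\Lambda+\Ecal)\chi$, where $\Lambda=\diag(zy_i)$ and $\Ecal\to0$ uniformly on $\Pi$. We look for a solution $\chi=(1+Y)G$ with $G$ diagonal and $Y$ zero on the diagonal. Let $\Lambda_1$ be the diagonal part of $\Ecal(1+Y)$. The equation is equivalent to
\[\h\frac{dY}{ds}-[\Lambda,Y]=\Ecal(1+Y)-(1+Y)\Lambda_1,\qquad\h\frac{dG}{ds}=(\Lambda+\Lambda_1)G.\]
The left side of the first equation has a right inverse bounded independently of $\h$, and $\Ecal\to0$. So the contraction principle gives a solution $Y\to0$. We may then take $G=e^{(Q+o(1))/\h}$. Hence $\Psi_AE_a=P(1+Y)G$ for a constant matrix $E_a$, and $\Psi_A^*\Psi_A\sim H_{E_a}$ on $\Pi$.

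Gronwall's inequality gives $\|\Psi_A(z)^{\pm1}\|\leq e^{L|z|/\h}$, where $L$ bounds $\|A\|$. Evaluating at $|z|=\sigma$, we get $\|E_a^{\pm1}\|\leq e^{(L'\sigma+o(1))/\h}$ with $L'$ independent of $\sigma$. The same two bounds compare $\Psi_A^*\Psi_A$ with $H_{E_a}$ on $|z|\leq\sigma$, up to a factor $e^{(L''\sigma+o(1))/\h}$ with $L''$ independent of $\sigma$. Letting $\sigma$ tend to $0$ slowly enough along the sequence proves \eqref{eq:sector}.

At the point $\rho e^{\ii\varphi_a}$, \eqref{eq:sector} gives $H_{E_{a-1}}\sim H_{E_a}$. So the entries $(E_a^{-1}E_{a-1})_{ij}$ with $u_i>u_j$ are close to $0$. The vanishing of these entries is exactly compatibility, and compatible systems exist. By \ref{T2}, $(E_a)$ is close to a compatible system $(E'_a)$. Let $x'\in\Xt$ be its tuple of flags, which is tame.

By Lemma~\ref{lem:model}\ref{m3} and \ref{T1}, the tuple of eigenvector flags is close to $x'$. Thus $x$ is eventually defined and is close to $x'$, hence tame. By \ref{T1}, the canonical frames of $x$ and $x'$ are close for a suitable choice of phases. All the rates depend only on $f$ and $\rho_0$. By parts \ref{m1} and \ref{m2} of Lemma~\ref{lem:model}, on a disk $D_{r_1}$ depending only on these rates we have
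\[\Psi_A^*\Psi_A\sim H_{E_a}\sim H_{E'_a}\sim H_{x'}\sim H_x.\qedhere\]
\end{proof}

\subsection{From flags to matrices}\label{sec:inverse}
Let $H(\theta)$ be a smooth loop of positive definite matrices on the circle $z=re^{\ii\theta}$. There is a unique smooth map $\Psi:D_r\to\GL_n(\C)$, holomorphic in the interior, such that $\Psi^*\Psi=H$ on the circle and $\Psi(0)$ is positive definite. It depends continuously on $H$ in the $C^\infty$ topology. This is the Iwasawa decomposition \cite[Theorem~8.1.1]{PS} of the loop $H^{1/2}$. Set
\[A[H]:=\h\Psi'\Psi^{-1}.\]
By uniqueness, $A[H]$ is $K$-equivariant in $H$.

\begin{proposition}\label{prop:inverse}
Fix $r$ and $L$. Let $x\in\Xt$ be tame, and suppose that on the circle $|z|=r$ we have
\begin{equation}\label{eq:admissible}
H\sim H_x\qquad\text{and}\qquad-LH\leq\h\,\partial_\theta H\leq LH.
\end{equation}
Then $\Psi^*\Psi\sim H_x$ on $D_r$. Moreover, every subsequence of $A[H]$ has a further subsequence that converges in $\Bcal_{r/2}$ to a point of $\Acal_{r/2}$.
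\end{proposition}
\begin{proof}
Write $A=A[H]$ and $B=\ii zA$. On the circle, $\h\,\partial_\theta H=\Psi^*(B+B^*)\Psi$, so $\|B+B^*\|\leq L$ there. Since $B$ is holomorphic and $B(0)=0$, the Schwarz integral formula gives
\begin{equation}\label{eq:Abound}
\|A(z)\|\leq\frac L{2\pi}\int_0^{2\pi}\frac{d\theta}{|re^{\ii\theta}-z|}\leq L'\log\frac{2r}{r-|z|}
\end{equation}
for a fixed constant $L'$.

Let $E_a$ be the canonical frames of $x$. On $(W_a\cup\Sigma_a\cup W_{a+1})\cap D_r$, consider the functions
\[g_a:=\h\log\bigl\|\Psi E_ae^{-Q/\h}\bigr\|,\]
which are subharmonic in the interior. Along a path, $g_a$ changes by at most $\int(\|A\|+\max|y_i|)\,|dz|$. The bound \eqref{eq:Abound} is integrable in the radial direction, so the $g_a$ are equicontinuous up to the boundary. They tend to $0$ on the circle by \eqref{eq:admissible}, and $g_a-g_{a-1}\to0$ on $W_a$ by Lemma~\ref{lem:model}\ref{m1}.

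Any subsequential limits of the $g_a$ thus glue to a continuous function on $D_r$ that vanishes on the circle. It is subharmonic away from $0$, hence on the whole open disk, so it is at most $0$. This shows that $g_a\leq o(1)$. The same argument applies to the inverse of $\Psi E_ae^{-Q/\h}$. Therefore $\Psi^*\Psi\sim H_x$ on $D_r$.

By \eqref{eq:Abound} and Montel's theorem, we may assume that $A$ converges locally uniformly in the open disk to some $A_\infty$. It remains to show that $\chr A_\infty=f$. Fix a small closed ball with center $z_0$ in the interior of $\Sigma_a\cap D_r$. Let $\psi$ be the $i$-th column of $\Psi E_ae^{-Q/\h}$. Then
\[\h\psi'=(A-y_i)\psi,\qquad\text{and}\qquad\h\log|\psi|\to0\quad\text{uniformly on the ball.}\]
Fix $\varepsilon>0$, and let $z_1$ maximize $\h\log|\psi(z)|-\varepsilon|z-z_0|$ on the ball. Then $z_1\to z_0$, and $|\psi(z)|\leq e\,|\psi(z_1)|$ whenever $|z-z_1|\leq\h/\varepsilon$. Cauchy's estimate gives
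\[|(A(z_1)-y_i(z_1))\psi(z_1)|=\h|\psi'(z_1)|\leq e\,\varepsilon\,|\psi(z_1)|.\]
Since $\varepsilon$ is arbitrary, $y_i(z_0)$ is an eigenvalue of $A_\infty(z_0)$. This holds for each of the $n$ distinct roots and for an open set of $z_0$. Hence $\chr A_\infty=f$.
\end{proof}

To produce loops satisfying \eqref{eq:admissible}, we smooth out $H_x$. Fix $L_0\geq2\max|\partial_\theta u_i|$, the maximum being taken over $D_{r_0}$. On the circle of radius $r$, define
\[H_x^\sharp(\theta):=\int_{-\pi}^{\pi}\exp\Bigl(-\frac{\pi L_0}\h\sqrt{\h^2+\sin^2(t/2)}\Bigr)H_x(re^{\ii(\theta-t)})\,dt.\]
This is a smooth loop, continuous in $(\h,x)$ and $K$-equivariant in $x$.

\begin{lemma}\label{lem:smooth}
If $x$ is tame, then $H_x^\sharp$ satisfies \eqref{eq:admissible} with $L=\pi L_0$.
\end{lemma}
\begin{proof}
The logarithmic derivative of the kernel is at most $\pi L_0/\h$ in absolute value, which gives the second condition. By Lemma~\ref{lem:model}\ref{m1}, the values of $H_x$ at the angles $\theta$ and $\theta-t$ agree up to a factor $e^{(L_0|t|+o(1))/\h}$. The kernel is at most $e^{-L_0|t|/\h}$, which gives the upper bound in $H_x^\sharp\sim H_x$. Integrating over $|t|\leq\h$ gives the lower bound.
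\end{proof}

\subsection{Proof of Theorem~\ref{thm:RH}}
From now on, $\h$ is a small positive number. Propositions~\ref{prop:WKB} and~\ref{prop:inverse} hold for all sequences, so their conclusions hold uniformly in compact families: a failure for arbitrarily small $\h$ would give a sequence contradicting them. All maps and homotopies below are $K$-equivariant.

Let $A:S\to\Acal_r$. By Proposition~\ref{prop:WKB}, $\Phi_{\h,\rho}\circ A$ is defined for all small $\h$, uniformly for $\rho$ in a compact subset of $(0,\lambda r]$. Its homotopy class is therefore independent of $\h$ and $\rho$, and we call it $\Phi_*[A]$. The same argument for $S\times[0,1]$ shows that it depends only on the class of $A$. It is natural in $S$ and compatible with restriction to smaller disks. We drop $\rho$ from the notation.

\smallskip
\emph{Surjectivity.} Let $x:S\to\Xt$, and fix $r$. Let $A_\h:S\to\Bcal_{r/2}$ be the restriction of $A[H_x^\sharp]$. By Lemma~\ref{lem:smooth} and Proposition~\ref{prop:inverse}, any sequence of values of $A_\h$ with $\h\to0$ has a subsequence converging to a point of $\Acal_{r/2}$. Together with Lemma~\ref{lem:retract} and Proposition~\ref{prop:WKB}, this gives $\h_1>0$ such that $\kappa\circ A_\h$ and
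\[\Phi_{\h'}\circ\bigl((1-t)A_\h+t\,\kappa\circ A_\h\bigr)\]
are defined for all $\h,\h'\leq\h_1$ and $t\in[0,1]$. Varying $\h'$ and $t$, we find that $\Phi_*[\kappa\circ A_\h]=[\Phi_\h\circ A_\h]$.

Let $\Psi$ be the factor of $H_x^\sharp$ and put $g:=\Psi(0)$, so that $\Psi_{A_\h}=\Psi g^{-1}$. Proposition~\ref{prop:inverse} at $z=0$ shows that $g$ is tame. It also gives $\Psi_{A_\h}^*\Psi_{A_\h}\sim H_{gE_a}$, where $E_a$ are the canonical frames of $x$. By Lemma~\ref{lem:model}\ref{m3}, the eigenvector flags that define $\Phi_\h\circ A_\h$ are close to the tame point $gx$. For small $\h$, the straight segment between them lies in $\Ncal$, and applying $\pi$ gives a homotopy from $\Phi_\h\circ A_\h$ to $gx$. Finally, $g$ is positive definite, so $g^tx$ is a homotopy from $x$ to $gx$. Thus $\Phi_*[\kappa\circ A_\h]=[x]$.

\smallskip
\emph{Injectivity.} Let $A^0,A^1:S\to\Acal_r$ satisfy $\Phi_*[A^0]=\Phi_*[A^1]$. Fix $\rho$, let $r_1$ be given by Proposition~\ref{prop:WKB}, and write $x^i_\h:=\Phi_\h\circ A^i$. Fix a small $\h_1$ and a homotopy from $x^0_{\h_1}$ to $x^1_{\h_1}$. For $\h\leq\h_1$, attach to its ends the homotopies $x^i_{\h'}$ with $\h'\in[\h,\h_1]$. We obtain a homotopy $x_t$ from $x_\h^0$ to $x_\h^1$.

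As $\h\to0$, any sequence of values of these homotopies is tame. Indeed, after passing to a subsequence, either the values stay in a compact set, or $\h'\to0$. In the second case they are tame with respect to $\h'$ by Proposition~\ref{prop:WKB}, and hence with respect to $\h\leq\h'$.

On the circle of radius $r_1$, with parameter $\h$, consider the following path of $S$-families of loops:
\[\Psi_{A^0}^*\Psi_{A^0}\ \rightsquigarrow\ H^\sharp_{x^0_\h}\ \rightsquigarrow\ H^\sharp_{x^1_\h}\ \rightsquigarrow\ \Psi_{A^1}^*\Psi_{A^1}.\]
The middle part is $H^\sharp_{x_t}$, and the outer parts are linear interpolations. The loops in the middle part satisfy \eqref{eq:admissible} by Lemma~\ref{lem:smooth}. The loop $\Psi_{A^i}^*\Psi_{A^i}$ satisfies it for $x=x_\h^i$: the first condition is Proposition~\ref{prop:WKB}, and the second holds because $A^i$ is bounded. Both conditions are preserved by convex combinations. So \eqref{eq:admissible} holds along the whole path, with one constant $L$.

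By Proposition~\ref{prop:inverse}, for small $\h$ the restrictions to $D_{r_1/2}$ of all the matrices $A[H]$ along this path lie in the domain of $\kappa$. At the endpoints, uniqueness of the factorization gives $A[\Psi_{A^i}^*\Psi_{A^i}]=A^i$, which $\kappa$ fixes. Applying $\kappa$, we obtain a homotopy in $\Acal_{r_1/2}$ between the restrictions of $A^0$ and $A^1$. This completes the proof.\qed

\end{document}
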